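\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[all,cmtip]{xy}
\usepackage[margin=1.28in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem*{theoremannounce}{Theorem}
\newtheorem*{acknowledgement}{Acknowledgement}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{convention}{Convention}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\DM}{\mathsf{DM}^{\mathrm{eff}}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}

\begin{document}
\title[Higher $K$-groups in exponent two]{On the higher $K$-groups of division algebras of exponent two}
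\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Quillen--Lichtenbaum property for central simple algebras of
exponent two, of arbitrary index, over all fields of characteristic not $2$ and
cohomological $2$-dimension at most three: locally at $2$, algebraic and \'etale
$K$-theory agree in all degrees $\geq2$. In particular, the reduced norm on
$K_{2}$ is an isomorphism.
\end{abstract}
\maketitle

Let $A$ be a central simple algebra over a field $k$. Since $A$ splits \'etale
locally, its \'etale $K$-groups are assembled from the same Galois cohomology as
those of $k$. One would therefore like to know when the comparison map
\begin{equation}
K_{n}(A)\longrightarrow K_{n}^{\et}(A)\label{eq_c}
\end{equation}
is bijective. For $A=k$ this is answered by the Quillen--Lichtenbaum conjecture,
now a theorem, in a range given by the cohomological dimension of $k$. Applying
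that theorem to the Severi--Brauer variety handles any $A$, but only in degrees
beyond roughly the index of $A$. The problem is to obtain a range which does not
depend on the index.

Kahn and Levine \cite{KL} have treated algebras of squarefree index. They, and
independently Merkurjev and Suslin \cite{MS}, showed that the kernel $SK_{2}(A)$
of the reduced norm $K_{2}(A)\rightarrow K_{2}(k)$ then vanishes. For general
index there are results over arithmetic fields. Local fields are understood
\cite{HLL,Mat}. Over global fields, Matsukawa \cite{Mat} has recently proved
$SK_{2}(A)=0$ and has bounded the possible defect in higher degrees in terms of
the index. He also treats $SK_{2}$ over various higher local fields, and
conjectures that it vanishes over two- and three-dimensional global fields
\cite[Conjecture 5.3.5]{Mat}.\medskip

We solve the problem in cohomological dimension three for algebras of exponent
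two, that is, for the Brauer classes of Clifford algebras. No arithmetic
hypothesis on $k$ is needed. The index of such algebras is unbounded, already in
cohomological dimension two \cite{Mer91}.

\begin{theoremannounce}
Let $k$ be a field with $\operatorname{char}k\neq2$ and $\cd_{2}k\leq3$, and let
$A$ be a central simple $k$-algebra of exponent at most two.

\begin{enumerate}
\item After localization at $2$, the map \eqref{eq_c} is bijective for all
$n\geq2$ and injective for $n=1$.

\item The reduced norm $K_{2}(A)\rightarrow K_{2}(k)$ is an isomorphism.
\end{enumerate}
\end{theoremannounce}

Only the prime $2$ is of interest, because $K(A)[\frac12]\simeq K(k)[\frac12]$.
The range in (1) is optimal, see Remark \ref{rmk_sharp}. The theorem applies to
function fields of complex threefolds and of $p$-adic curves, including $p=2$.
It also applies to the non-real two-dimensional global fields of characteristic
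$\neq2$, where (2) gives the exponent two case of Matsukawa's conjecture. In
Corollary \ref{cor_schemes} we deduce a version for Azumaya algebras, and for
families of quadrics of any dimension.\medskip

Where does the exponent enter?\medskip

The spectrum $K(A)$ has a filtration by weights. In Theorem \ref{thm_high} we
show, using conics, that the part of weight $\geq2$ already maps isomorphically
onto $K_{n}^{\et}(A)$ for $n\geq2$. What remains is the layer of weight one,
which a priori has homotopy in infinitely many degrees. In exponent two, duality
gives an action of the group $C_{2}$ of order two on $K(A)$. On the layer of
weight one this action is a scalar, so every unwanted homotopy group is visible
in the Tate construction. But the Tate construction of $K(A)$ computes Witt
groups, and the odd Witt groups of a simple algebra are zero. This is Theorem
\ref{thm_one}. The argument gives nothing for other exponents.

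\begin{acknowledgement}
The weight filtration, and the motivic triangle of a conic used in
\S\ref{sect_high}, are due to Kahn and Levine \cite{KL}. The duality action on
the motivic $K$-theory spectrum and its slices has been used by R\"ondigs,
Spitzweck and \O stv\ae r \cite{RSO} and by Heard \cite{Heard} to pass from
motivic cohomology to hermitian $K$-theory. We argue in the opposite direction.
\end{acknowledgement}

\section{The twisted theories}

\begin{convention}
Until Corollary \ref{cor_schemes}, $k$ and $A$ are as in the Theorem. All
spectra, motives and abelian groups are localized at $2$. By the transfer,
purely inseparable extensions then do not change $K$-theory, so we may and do
assume that $k$ is perfect. An extension of $k$ of transcendence degree $e$ has
$\cd_{2}\leq3+e$. By Merkurjev's theorem \cite{Mer81}, we may also assume
\[
A=D_{1}\otimes\cdots\otimes D_{m}
\]
with quaternion algebras $D_{i}$. We write $Y_{i}$ for the conic of $D_{i}$.
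\end{convention}

\subsection{Kahn--Levine's filtration}

Let $\DM$ be the category of effective motives over $k$, with arbitrary direct
sums. For $N\in\DM$ and a field $E/k$, we write $\Gamma(E,N)$ for the complex
of derived sections of $N$ over $E$. Besides Gysin triangles and the
cancellation theorem, we use three standard facts.

\begin{enumerate}
\item[(M1)] The motives $M(W)$ of smooth projective varieties generate $\DM$ as
a localizing subcategory. For positive characteristic see \cite{Bon}.

\item[(M2)] If $W$ is smooth projective of pure dimension $w$, then
$\Gamma(E,M(W)\otimes N)\simeq R\Gamma(W_{E},N(w))[2w]$. This is Poincar\'e
duality, see \cite[Lecture 20]{MVW}.

\item[(M3)] On smooth varieties, $\Z/2(n)$ is the truncation $\tau_{\leq n}$ of
the derived direct image of $\Z/2$ from the \'etale to the Zariski site.
Likewise, $\Z(n)$ is the truncation $\tau_{\leq n+1}$ of its \'etale version
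\cite{Voe}.
\end{enumerate}

We write $H^{i}(-)$ for \'etale cohomology with coefficients in $\Z/2$, and
$\mathcal{H}^{i}$ for its Zariski sheafification.

Let $\Z_{A}\subseteq\Z$ be the subsheaf with transfers whose value on a smooth
connected $U$ is $\ind(A_{k(U)})\Z$. Put $\Z_{A}(q):=\Z_{A}\otimes\Z(q)$. Let
$\KGL^{A}$ be the $(2,1)$-periodic motivic spectrum which represents the
$K$-theory $K(X;A)$ of perfect complexes of
$\mathcal{O}_{X}\otimes A$-modules. Write $f_{q}$ for effective covers and
$s_{q}$ for slices.

\begin{theorem}[Kahn--Levine \cite{KL}, Levine \cite{Lev}; see also \cite{ENY}]
\label{thm_KL}
The slice $s_{q}\KGL^{A}$ is the Eilenberg--Mac Lane spectrum of the motive
$\Z_{A}(q)[2q]$, for all $q\geq0$. For $k'/k$ finite, the spectrum
$(f_{q}\KGL^{A})(k')$ is $q$-connective, and for $q=0$ it is $K(A_{k'})$.
\end{theorem}

We abbreviate $F^{q}:=(f_{q}\KGL^{A})(k)$. Thus there are cofiber sequences
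\begin{equation}
F^{q+1}\longrightarrow F^{q}\longrightarrow\Gamma(k,\Z_{A}(q))[2q],
\label{eq_layers}
\end{equation}
with $F^{0}=K(A)$ and $F^{1}=\tau_{\geq1}K(A)$.

\subsection{The \'etale theory}

Suppose $F$ is a presheaf of spectra on the small \'etale site of $k$. We write
$F^{\et}$ for the global sections of its hypersheafification. There is a
spectral sequence
\[
H^{s}(k,\pi_{t}F(\bar{k}))\Longrightarrow\pi_{t-s}F^{\et}.
\]
It lies in the columns $0\leq s\leq4$, since the coefficients are $2$-local and
$\cd_{2}k\leq3$. Hence the exact functor $(-)^{\et}$ preserves direct sums and
lowers connectivity by at most four. It kills every presheaf with
$F(\bar{k})=0$.

We apply this to the terms of \eqref{eq_layers}, regarded as presheaves, and set
$K^{\et}(A):=(F^{0})^{\et}$. As $\Z_{A}=\Z$ over a splitting field, the \'etale
version of the $q$-th layer is $R\Gamma_{\et}(k,\Z(q))[2q]$.

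\section{The higher weights\label{sect_high}}

\begin{theorem}
\label{thm_high}The composite $F^{2}\rightarrow K(A)\rightarrow K^{\et}(A)$
induces an equivalence $F^{2}\simeq\tau_{\geq2}K^{\et}(A)$. Moreover, the map
$K_{1}^{\et}(A)\rightarrow K_{1}(A_{\bar{k}})=\bar{k}^{\times}$ is injective.
\end{theorem}

The proof occupies this section. Its subject is the motive
\[
M:=\Z/\Z_{A}.
\]
This motive is killed by $\ind A$, a power of two, and it vanishes over every
base on which $A$ is split.

\begin{lemma}
\label{lem_three}We have $\Gamma(k,M\otimes N(q))=0$ for all $N\in\DM$ and
$q\geq3$.
\end{lemma}

\begin{proof}
We claim that $\Gamma(k,N(q)/2)\rightarrow\Gamma(-,N(q)/2)^{\et}$ is an
equivalence for every $N\in\DM$. Both sides are exact in $N$ and preserve sums.
By (M1) we may therefore take $N=M(W)$, with $W$ smooth projective of dimension
$w$. The sheaves $\mathcal{H}^{i}$ on $W$ vanish for $i>3+w$, and $q+w\geq3+w$.
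By (M2) and (M3), our presheaf is thus
$k'\mapsto R\Gamma_{\et}(W_{k'},\Z/2)[2w]$, which is a hypersheaf. This proves
the claim.

Now replace $N$ by $M\otimes N$. This motive vanishes over $\bar{k}$, so
$\Gamma(k,M\otimes N(q))/2=0$. Since $\Gamma(k,M\otimes N(q))$ is killed by a
power of two, it is zero.
\end{proof}

To gain one more weight we use conics. For a smooth conic $C$ over $k$, the
fundamental class and the structure map give morphisms
\[
\Z(1)[2]\longrightarrow M(C)\longrightarrow\Z
\]
with composite zero. Let $P_{C}$ be the cone of the first one, and let $I_{C}$
be the cone of the induced morphism $P_{C}\rightarrow\Z$. If $C$ has a rational
point, then $I_{C}=0$. In general $I_{C}$ is therefore killed by $2$, by the
transfer from a quadratic extension.

\begin{lemma}
\label{lem_conic}Let $E/k$ be finitely generated with $\cd_{2}E\leq j+1$, where
$j\geq0$. Then $\Gamma(E,I_{C}(j))=0$.
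\end{lemma}

\begin{proof}
We write $C$ for $C_{E}$, and $x$ runs through its closed points.

(Step 1) The corestriction $\bigoplus_{x}H^{j}(E(x))\rightarrow H^{j}(E)$ is
surjective. Indeed, let $\alpha\in H^{2}(E)$ be the class of $C$. Over any field
of characteristic zero, the sequence
\[
\bigoplus\nolimits_{x}H^{j}(E(x))\longrightarrow H^{j}(E)
\overset{\cup\alpha}{\longrightarrow}H^{j+2}(E)
\]
is exact by \cite[Theorem 2.1]{OVV}, and in our case the last group vanishes.

In characteristic $p>2$ we may pass to the perfect closure of $E$. Let $L$ be
the fraction field of its Witt vectors. Lift $C$ to a conic with good reduction
over $L$, and lift $h\in H^{j}(E)$ to an unramified class $\tilde{h}$. The
product of $\tilde{h}$ with the lift of $\alpha$ is zero. Thus
$\tilde{h}=\sum\operatorname{cor}_{L_{i}/L}(y_{i})$, where the lifted conic has
a point over each $L_{i}$. Multiplying by the class $(p)$ and taking residues
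gives $h=\sum\operatorname{cor}_{E_{i}/E}\partial((p)\cup y_{i})$. Here $E_{i}$
is the residue field of $L_{i}$, and $C(E_{i})\neq\varnothing$ by properness.

(Step 2) We have $H^{s}(E)=0$ for $s\geq j+2$, and the geometric $H^{1}$ of $C$
vanishes. By the Hochschild--Serre spectral sequence, the trace maps
\[
H^{j+2}(C)\longrightarrow H^{j}(E)\qquad\text{and}\qquad
H^{j+3}(C)\longrightarrow H^{j+1}(E)
\]
are bijective. By Step 1, the Gysin map
$\bigoplus_{x}H^{j}(E(x))\rightarrow H^{j+2}(C)$ is then surjective. Its
cokernel is $H^{0}(C,\mathcal{H}^{j+2})$. Since $\mathcal{H}^{i}=0$ on $C$ for
$i>j+2$, we also have $H^{1}(C,\mathcal{H}^{j+2})=H^{j+3}(C)$. Altogether,
\begin{equation}
H^{0}(C,\mathcal{H}^{j+2})=0\qquad\text{and}\qquad
H^{1}(C,\mathcal{H}^{j+2})\overset{\sim}{\longrightarrow}H^{j+1}(E).
\label{eq_kato}
\end{equation}

(Step 3) It suffices to show $\Gamma(E,I_{C}(j))/2=0$. By (M2) this is the total
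complex of pullback and pushforward,
\[
\Gamma(E,\Z/2(j+1))[2]\longrightarrow R\Gamma(C,\Z/2(j+1))[2]\longrightarrow
\Gamma(E,\Z/2(j)).
\]
The analogous total complex in \'etale cohomology is acyclic, again by
Hochschild--Serre. By (M3), the cones of the three comparison maps to \'etale
cohomology are
\[
0,\qquad R\Gamma(C,\mathcal{H}^{j+2})[-j],\qquad H^{j+1}(E)[-j-1].
\]
The pushforward between the last two is a quasi-isomorphism by \eqref{eq_kato}.
\end{proof}

\begin{lemma}
\label{lem_tensor}For all $N\in\DM$ and $q\geq2$, the map
$\Gamma(k,N\otimes P_{C}(q))\rightarrow\Gamma(k,N(q))$ is an equivalence.
\end{lemma}

\begin{proof}
We have to show $\Gamma(k,N\otimes I_{C}(q))=0$. By (M1) and (M2) it is enough
to show $R\Gamma(W,I_{C}(q+w))=0$ for $W$ smooth projective of dimension $w$.
Filter this complex by the codimension of supports. By the Gysin isomorphism and
cancellation, a point $x\in W$ whose closure has dimension $e$ contributes a
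shift of $\Gamma(k(x),I_{C}(q+e))$. As $\cd_{2}k(x)\leq3+e\leq(q+e)+1$, this is
zero by Lemma \ref{lem_conic}.
\end{proof}

\begin{lemma}
\label{lem_two}For $q\geq2$, the map
$\Gamma(k,\Z_{A}(q))\rightarrow\Gamma(k,\Z(q))$ is an equivalence.
\end{lemma}

\begin{proof}
Put $P:=P_{Y_{1}}\otimes\cdots\otimes P_{Y_{m}}$ and
$Y:=Y_{1}\times\cdots\times Y_{m}$. Applying Lemma \ref{lem_tensor} $m$ times
gives
\[
\Gamma(k,M(q))\simeq\Gamma(k,M\otimes P(q)).
\]
Choose a dense open $U\subseteq Y$ over which $A$ is a matrix algebra, with
structure map $u$. Then $u^{\ast}M=0$, and so
$M\otimes M(U)=u_{\sharp}u^{\ast}M=0$ by the projection formula.

The cone of $M(U)\rightarrow M(Y)$ lies in $\DM(1)$, by the Gysin triangles of a
smooth stratification of $Y\setminus U$. The cone of $M(Y)\rightarrow P$ lies in
$\DM(1)$ by construction. Thus the cone of $M(U)\rightarrow P$ has the form
$N(1)$ with $N$ effective, and $M\otimes P\simeq M\otimes N(1)$. Since
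$q+1\geq3$, Lemma \ref{lem_three} yields $\Gamma(k,M(q))=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_high}]
Let $Q^{q}$ be the cofiber of $F^{q}\rightarrow(F^{q})^{\et}$. It is
$(q-4)$-connective. Suppose $q\geq2$. By Lemma \ref{lem_two} and (M3), the
homotopy groups of the cofiber of $Q^{q+1}\rightarrow Q^{q}$ are the groups
\[
H_{\et}^{i}(k,\Z(q))=H^{i-1}(k,\Q_{2}/\Z_{2}(q)),\qquad i\geq q+2,
\]
placed in degree $2q-i$. These vanish unless $q=2$ and $i=4$. Hence
$Q^{3}\simeq Q^{q}$ for all $q\geq3$, so $Q^{3}=0$, and $Q^{2}$ is concentrated
in degree zero. It follows that
\[
F^{2}\simeq\tau_{\geq1}(F^{2})^{\et},\qquad\text{and in particular}\qquad
\pi_{1}(F^{2})^{\et}=0.
\]
The two remaining layers of $K^{\et}(A)$ are
$R\Gamma_{\et}(k,\mathbb{G}_{m})[1]$ and $R\Gamma_{\et}(k,\Z)$. The first has
$\pi_{1}=k^{\times}$ and no higher homotopy. The second has no homotopy in
positive degrees. Both assertions now follow from the long exact sequences.
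\end{proof}

\section{Proof of bijectivity}

\subsection{Recollections on $L$-theory}

Let $\mathsf{D}$ be a $k$-linear dg category with weak equivalences and a
duality $\sharp$, in the sense of Schlichting \cite{Sch}. Each shifted duality
$\sharp_{n}:=[n]\circ\sharp$ defines an action of $C_{2}$ on $K(\mathsf{D})$.
We write $K^{[n]}(\mathsf{D})$ for the resulting spectrum with action, and
$(-)^{tC_{2}}$ for the Tate construction. There is a natural map
\begin{equation}
L^{[n]}(\mathsf{D})\longrightarrow K^{[n]}(\mathsf{D})^{tC_{2}},\label{eq_xi}
\end{equation}
and $\pi_{i}L^{[n]}(\mathsf{D})$ is the Witt group of non-degenerate symmetric
forms for $\sharp_{n-i}$. Both sides send localization sequences of categories
with duality to fiber sequences. The map \eqref{eq_xi} has the same fiber as the
map from Grothendieck--Witt theory to $K^{[n]}(\mathsf{D})^{hC_{2}}$. For all
this see \cite[\S\S6--7]{Sch}. The homotopy fixed point theorem of Berrick,
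Karoubi, Schlichting and \O stv\ae r therefore gives the following.

\begin{theorem}[\cite{BKSO}]
\label{thm_BKSO}Let $X$ be a smooth quasi-projective variety over a field of
characteristic $\neq2$ and finite cohomological $2$-dimension. Then
\eqref{eq_xi} is an equivalence for $\mathsf{D}=\Perf(X)$ and every $n$.
\end{theorem}

We shall also need one computation. Let $H$ be an abelian group on which $C_{2}$
acts by $-1$. Then
\begin{equation}
\pi_{-1}(\Sigma^{n}H)^{tC_{2}}=\widehat{H}^{n+1}(C_{2},H)=
\begin{cases}
{}_{2}H & \text{for $n$ odd,}\\
H/2 & \text{for $n$ even,}
\end{cases}
\label{eq_tate}
\end{equation}
where ${}_{2}H$ is the subgroup of elements killed by $2$.

\subsection{Proof}

\begin{theorem}
\label{thm_one}We have $H^{i}(k,\Z_{A}(1))=0$ for all $i\neq1$, and
$K_{1}(A)\rightarrow K_{1}^{\et}(A)$ is injective.
\end{theorem}

We first put a suitable action on $\KGL^{A}$. For $X$ smooth quasi-projective
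and $0\leq j\leq m$, let $\mathsf{D}_{j}(X)$ be the quotient of
$\Perf(X\times Y_{1}\times\cdots\times Y_{j})$ by the thick subcategory
generated by the pullbacks along the $j$ projections which omit one conic. This
subcategory is stable under the usual duality, so $\mathsf{D}_{j}(X)$ inherits a
duality $\sharp$.

The category $\Perf(X\times Y_{i})$ has a semiorthogonal decomposition into
$\Perf(X)$ and $\Perf(X;D_{i})$, see \cite{Ber}. Taking products of these
decompositions gives equivalences
\[
\mathsf{D}_{j}(X)\simeq\Perf(X;D_{1}\otimes\cdots\otimes D_{j}),
\]
natural in $X$, as well as localization sequences of categories with duality
\begin{equation}
\mathsf{D}_{j}(X)\longrightarrow\mathsf{D}_{j}(X\times Y_{j+1})\longrightarrow
\mathsf{D}_{j+1}(X).\label{eq_loc}
\end{equation}

\begin{lemma}
\label{lem_action}There is an action of $C_{2}$ on the motivic spectrum
$\KGL^{A}$ which induces inversion on $K_{1}(A_{\bar{k}})=\bar{k}^{\times}$ and
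satisfies
\[
\pi_{-1}(F^{1})^{tC_{2}}=0.
\]
\end{lemma}

\begin{proof}
(Step 1) We choose a shift of the duality. Let $V$ be the object of
$\mathsf{D}:=\mathsf{D}_{m}(k)$ corresponding to the simple $A$-module. Every
object of $\mathsf{D}$ is a finite sum of shifts of $V$, and there are no
non-zero morphisms between different shifts. Hence $V^{\sharp_{n}}\cong V$ for
some $n$. Transposition is an involution of the non-zero vector space
$\Hom(V,V^{\sharp_{n}})$, so it has an eigenvector. By Schur's lemma this is a
non-degenerate form on $V$, either symmetric or skew. In the skew case it
defines a symmetric form on $V[1]$ for $\sharp_{n+2}$. After renaming, $V$
carries a non-degenerate symmetric form for $\sharp_{n}$.

(Step 2) The structure sheaf of the point $0\in\mathbb{P}^{1}$ has a
non-degenerate symmetric form for the once shifted duality. The external product
with it gives $C_{2}$-equivariant maps
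\[
K^{[r]}(\mathsf{D}_{m}(X))\longrightarrow
K^{[r+1]}(\mathsf{D}_{m}(X\times\mathbb{P}^{1})\text{ on }X\times0),
\]
natural in $X$; compare \cite[\S9]{Sch}. If we forget the action, these are the
periodicity equivalences of $\KGL^{A}$. So the presheaves
$K^{[n+r]}(\mathsf{D}_{m}(-))$ for $r\geq0$ form a motivic spectrum with
$C_{2}$-action, whose underlying spectrum is $\KGL^{A}$. By functoriality,
$C_{2}$ acts on its effective covers, its slices and their \'etale versions.

Over $\bar{k}$, the object $V$ is a sum of copies of one indecomposable object
$V'$, and $V'$ is self-dual because $V$ is. The group $K_{1}(A_{\bar{k}})$
consists of the classes of the scalar automorphisms $\lambda$ of $V'$. The
action sends an automorphism to the inverse of its dual, so it sends $\lambda$
to $\lambda^{-1}$.

(Step 3) The map \eqref{eq_xi} is an equivalence for all $\mathsf{D}_{j}(X)$.
For $j=0$ this is Theorem \ref{thm_BKSO}, and \eqref{eq_loc} gives the inductive
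step. Thus $\pi_{-1}K(A)^{tC_{2}}$ is the Witt group of $\mathsf{D}$ for
$\sharp_{n+1}$.

This duality exchanges $V[i]$ and $V[1-i]$. Given a non-degenerate form on an
object, write the object as $T_{+}\oplus T_{-}$, collecting the summands $V[i]$
with $i\geq1$ and with $i\leq0$ respectively. There are no non-zero morphisms
from $T_{+}$ to its dual, and the same holds for $T_{-}$. Hence the form is
hyperbolic, and $\pi_{-1}K(A)^{tC_{2}}=0$.

Finally, consider the exact sequence
\[
\pi_{0}K(A)^{tC_{2}}\longrightarrow\widehat{H}^{0}(C_{2},K_{0}(A))
\longrightarrow\pi_{-1}(F^{1})^{tC_{2}}\longrightarrow\pi_{-1}K(A)^{tC_{2}}=0.
\]
The symmetric form on $V$ is a homotopy fixed point lifting the generator $[V]$
of $K_{0}(A)$. So the first map is surjective.
\end{proof}

\begin{lemma}
\label{lem_scalar}As a spectrum with $C_{2}$-action, the cofiber $S$ of
$F^{2}\rightarrow F^{1}$ decomposes as
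\[
S\simeq\bigoplus_{n\geq1}\Sigma^{n}H_{n},\qquad H_{n}:=H^{2-n}(k,\Z_{A}(1)),
\]
where $C_{2}$ acts on each $H_{n}$ by $-1$.
\end{lemma}

\begin{proof}
Effective motivic spectra carry a $t$-structure which is detected by the
homotopy sheaves of weight zero, and these sheaves are jointly conservative
\cite{Bac}. In particular, the zeroth homotopy sheaf is an exact and faithful
functor on the heart. By Theorem \ref{thm_KL}, the spectrum $s_{0}\KGL^{A}$ lies
in the heart, with homotopy sheaf $\Z_{A}$. Its space of endomorphisms is
therefore discrete and embeds in $\operatorname{End}(\Z_{A})$. An endomorphism
of the sheaf $\Z_{A}$ is a scalar, because $\Z_{A}(k)$ has finite index in the
torsion-free group $\Z_{A}(U)$ for each connected $U$.

Since $s_{1}\KGL^{A}$ is a Tate suspension of $s_{0}\KGL^{A}$, it follows that
its space of automorphisms is the discrete group of scalars $\Z_{(2)}^{\times}$.
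So every action of $C_{2}$ on $s_{1}\KGL^{A}$, including all its coherences, is
equivalent to the action by a scalar $\pm1$ on the motive $\Z_{A}(1)[2]$.
Evaluating $\pi_{1}$ over $\bar{k}$ shows that our scalar is $-1$.

Thus $S$ is the complex $\Gamma(k,\Z_{A}(1))[2]$ tensored with the sign
representation. This complex is $1$-connective, and like every complex of
$\Z_{(2)}$-modules it is the sum of its shifted homology groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_one}]
Put $R:=K_{1}^{\et}(A)$. By Theorem \ref{thm_high}, the comparison map gives a
morphism of cofiber sequences of spectra with $C_{2}$-action
\[
\xymatrix{
F^{2}\ar[r]\ar@{=}[d] & F^{1}\ar[r]\ar[d] & S\ar[r]^-{\delta}\ar[d]^{g} &
\Sigma F^{2}\ar@{=}[d]\\
F^{2}\ar[r] & \tau_{\geq1}K^{\et}(A)\ar[r] & \Sigma R\ar[r] & \Sigma F^{2}.
}
\]
In particular, $\delta$ factors over $g$. A class in $\pi_{-1}S^{tC_{2}}$ which
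is killed by $g$ therefore lifts to $\pi_{-1}(F^{1})^{tC_{2}}$, and this group is
zero by Lemma \ref{lem_action}. Hence
\begin{equation}
g_{\ast}:\pi_{-1}S^{tC_{2}}\longrightarrow\pi_{-1}(\Sigma R)^{tC_{2}}
\qquad\text{is injective.}\label{eq_inj}
\end{equation}

Let $n\geq2$. By Lemma \ref{lem_scalar}, $\Sigma^{n}H_{n}$ is an equivariant
direct summand of $S$. The space of maps $\Sigma^{n}H_{n}\rightarrow\Sigma R$ is
contractible, so $g$ is equivariantly null on this summand. By \eqref{eq_inj}
and \eqref{eq_tate}, we obtain ${}_{2}H_{n}=0$ for $n$ odd and $H_{n}/2=0$ for
$n$ even. On the other hand, $H^{2-n}(k,\Z(1))=0$. So $H_{n}$ is a quotient of
$H^{1-n}(k,M(1))$ and is killed by a power of two. In both cases $H_{n}=0$.

For $n=1$ we have $H_{1}=K_{1}(A)$. The action on $R\subseteq\bar{k}^{\times}$
is by $-1$, so \eqref{eq_inj} and \eqref{eq_tate} say that
$K_{1}(A)\rightarrow R$ is injective on ${}_{2}K_{1}(A)$. Any element of the
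kernel of $K_{1}(A)\rightarrow R$ dies over a finite extension of $k$. By the
transfer it is torsion, hence $2$-primary torsion. So the kernel is zero.
\end{proof}

\begin{proof}[Proof of the Theorem]
By Theorem \ref{thm_one} and \eqref{eq_layers}, the map
$\pi_{n}F^{2}\rightarrow K_{n}(A)$ is bijective for $n\geq2$. Together with
Theorem \ref{thm_high} and the second assertion of Theorem \ref{thm_one}, this
gives (1).

For (2), the reduced norm is bijective after inverting $\ind A$, so we may
continue to work locally at $2$. Over any field we have natural maps
\[
K_{2}(k)=H^{2}(k,\Z(2))\overset{\iota}{\longleftarrow}H^{2}(k,\Z_{A}(2))
=\pi_{2}F^{2}\overset{e}{\longrightarrow}K_{2}(A).
\]
If $A$ is split, the reduced norm is the Morita isomorphism and
$\Nrd\circ e=\iota$. The reduced norm is compatible with extension to the
function field $k(X)$ of the Severi--Brauer variety of $A$, and
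$K_{2}(k)\rightarrow K_{2}(k(X))$ is injective because $k$ is algebraically
closed in $k(X)$, see \cite{Sus87}. Thus $\Nrd\circ e=\iota$ holds over $k$ as
well. We have just seen that $e$ is bijective, and $\iota$ is bijective by Lemma
\ref{lem_two}.
\end{proof}

We now drop the Convention. Let $L_{K(1)}$ denote $K(1)$-localization at the
prime $2$.

\begin{corollary}
\label{cor_schemes}Let $X$ be a regular noetherian $\Z[\frac12]$-scheme of
finite dimension whose residue fields all have $\cd_{2}\leq3$. Let $K$ be either

\begin{enumerate}
\item $K(X;\mathcal{A})$ for an Azumaya algebra $\mathcal{A}$ whose Brauer class
is killed by $2$, or

\item $K(Y)$ for a smooth family of projective quadrics $Y\rightarrow X$ of any
relative dimension.
\end{enumerate}

Then, for every $\nu\geq1$, the map
$\pi_{n}(K/2^{\nu})\rightarrow\pi_{n}(L_{K(1)}K/2^{\nu})$ is bijective for
$n\geq3$ and injective for $n=2$.
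\end{corollary}

\begin{proof}
Call a spectrum $T$ \emph{good} if the cofiber of
$T/2^{\nu}\rightarrow L_{K(1)}T/2^{\nu}$ has no homotopy in degrees $>2$. Good
spectra are closed under sums and extensions, and we have to show that $K$ is
good.

Let $A$ and $k$ be as in the Theorem. By part (1), the cofiber of
$K(A)/2^{\nu}\rightarrow K^{\et}(A)/2^{\nu}$ lies in degrees $\leq2$. The
presheaf $k'\mapsto L_{K(1)}K(A_{k'})$ is an \'etale hypersheaf
\cite[Theorem 7.14]{CM}. By Suslin's computation \cite{Sus84}, the resulting map
$K^{\et}(A)/2^{\nu}\rightarrow L_{K(1)}K(A)/2^{\nu}$ is given on stalks by
$ku/2^{\nu}\rightarrow KU/2^{\nu}$. Its cofiber therefore lies in negative
degrees. So $K(A)$ is good.

By Swan \cite{Swan}, the $K$-theory of a smooth quadric over $k$ is the sum of
copies of $K(k)$ and of the $K$-theory of its even Clifford algebra. The simple
factors of this algebra have exponent at most two over their centers. So the
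$K$-theory of the quadric is good. Finally, filter $K$ by the codimension of
supports in $X$. By localization and d\'evissage, the finitely many layers are
sums of spectra of the two kinds just treated.
\end{proof}

\begin{remark}
\label{rmk_sharp}The map \eqref{eq_c} need not be surjective for $n=1$. Take a
biquaternion division algebra $A$ over a field $k_{0}$ of characteristic zero and
cohomological dimension two \cite{Mer91}, and let $k=k_{0}((t))$. The proof of
Theorem \ref{thm_high} identifies $K_{1}^{\et}(A_{k})$, locally at $2$, with the
kernel of a boundary map $k^{\times}\rightarrow H_{\et}^{4}(k,\Z(2))$. Up to
sign, this map is the cup product with the class of $A$, see \cite{KL}. So it
kills $t^{2}$. However, the valuation of every reduced norm is divisible by four.
\end{remark}

We have no replacement for Lemma \ref{lem_action} in other exponents, and we
leave the following open.

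\begin{conjecture}
If $\ell\neq\operatorname{char}k$ and $\cd_{\ell}k\leq3$, then part (1) of the
Theorem holds locally at $\ell$ for every central simple $k$-algebra.
\end{conjecture}

In degree one, this amounts to Suslin's conjecture \cite{Sus91} that $SK_{1}$
vanishes over fields of cohomological dimension three.

\end{document}
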